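# A $(6/5+\varepsilon)$-Approximation for Two-Edge Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the 2-Edge-Connected Spanning Subgraph Problem (2ECSS), one looks for a smallest set of edges that keeps a given graph 2-edge-connected. Hommelsheim, Lindermayr, and Liu gave the first approximation ratio below $5/4$. The best ratio known so far is $59/48+\varepsilon>1.229$, obtained by combining results of Jabal Ameli and of Noguchi and Terao. We give a deterministic $(6/5+\varepsilon)$-approximation for every $\varepsilon>0$. The algorithm starts from a 2-matching without triangles and squares, and $6/5$ is the best ratio that this lower bound can certify.

## 1 Introduction

Designing a sparse network that survives the failure of one link is a basic task in network design. Its unweighted form is 2ECSS: given a 2-edge-connected (2EC) graph $G$, find a 2EC spanning subgraph with the fewest edges.

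The problem is APX-hard [CL99]. Its approximation ratio was lowered to $3/2$ [KV94], $4/3$ [SV14, HVV19], $1.326$ [GGJ23], $1.3+\varepsilon$ [KN23], and $5/4$ [BGG+25]. Hommelsheim, Lindermayr, and Liu [HLL26] reached $5/4-10^{-6}$. They also showed that a PTAS for 2-edge covers without 3-cycle and 4-cycle components would give $1.24+\varepsilon$. Noguchi and Terao [NT26] recently found such a PTAS. Combining it with a preprint of Jabal Ameli [Ame26], they obtain $59/48+\varepsilon$. We prove the following.

**Theorem 1.** *For every $\varepsilon>0$, 2ECSS has a deterministic polynomial-time $(6/5+\varepsilon)$-approximation algorithm.*

We keep the four stages of [GGJ23, BGG+25, HLL26]: preprocessing, a canonical starting solution, bridge covering, and gluing. At ratio $6/5$, a 5-cycle can pay for exactly one edge, so no step can afford any loss. We deal with this as follows.

- We work with the paths and cycles of a 2-matching rather than with a 2-edge cover. A route can then cross any component at no loss, except when it touches only the middle vertex of a three-vertex path. We avoid this case by packing such paths into *rings*.
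- We cover bridges with a single lemma that rotates a path once, as in Pósa's technique [Pós76]. No loans are needed.
- For gluing, we group the boundary vertices of each component into at most three *classes*. If no profitable cycle exists, the classes lead to a small vertex cut, which preprocessing has excluded.

### 1.1 Related Work

The closest earlier work is [HLL26]. We take the idea of removing cycle cuts from it, and its rich vertices anticipate our use of paths as components. Contractible subgraphs and the removal of 2-vertex cuts come from [HVV19, GGJ23]. The removal of 3-vertex cuts by gadgets comes from [GHL24] and was extended in [HLL26]. We need it for smaller sides, so we reprove these reductions.

Gluing onto one huge component is the idea of [BGG+25]. Berman and Karpinski [BK06] used local search on 2-matchings with secondary objectives for $(1,2)$-TSP. We know [Ame26] only through its description in [NT26].

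### 1.2 Preliminaries

Let $G=(V,E)$ and $n=|V|$. For $X\subseteq V$, let $N(X)$ be the set of neighbors of $X$ outside $X$, and let $\overline X=V\setminus(X\cup N(X))$. We write $G/X$ for the graph with $X$ identified to one vertex. A *$k$-path* is a path with $k$ vertices, and $|C|$ is the number of vertices of a cycle $C$.

Let $\mathrm{opt}=\mathrm{opt}(G)\ge n$ be the optimum. For $W\subsetneq V$, a *cover* of $W$ is a 2EC spanning subgraph of $G/(V\setminus W)$, and $\mathrm{opt}(W)$ is the minimum size of a cover. Every solution has at least $\mathrm{opt}(W)$ edges incident to $W$. If $W\neq\emptyset$, then $\mathrm{opt}(W)\ge|W|+1$.

A *2-matching* is an edge set of maximum degree at most 2. It is *$C_{\le4}$-free* if it has no cycle of length 3 or 4. We count isolated vertices as 1-paths. Our only nonclassical tool is the following.

**Theorem 2** ([NT26, Theorem 4]). *For every fixed $\varepsilon\in(0,1)$, a deterministic polynomial-time algorithm finds a $C_{\le4}$-free 2-matching of a simple graph whose size is at least $1-\varepsilon$ times the maximum.*

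## 2 Overview of Our Approach

Fix $\varepsilon\in(0,1)$ and let $K=\lceil1/\varepsilon\rceil+15$.

### 2.1 Reduction to Structured Graphs

A 2EC subgraph with $m$ edges is *contractible* if every solution has at least $\frac56m$ edges inside its vertex set.

**Definition 1 (structured graph).** $G$ is *structured* if it is simple and 2-vertex-connected, $n>K^2$, and the following hold for all $X\subseteq V$.

- **(S1)** No subgraph with between 2 and $K+9$ vertices is contractible.
- **(S2)** If $|N(X)|\le2$, then $|X|\le1$ or $|\overline X|\le1$.
- **(S3)** If $|N(X)|\le3$, then $|X|\le8$ or $|\overline X|\le8$.
- **(S4)** If $|N(X)|=3$ and $|X|=8$, then $G[X\cup N(X)]$ is Hamiltonian.
- **(S5)** If $|N(X)|=3$ and $5\le|X|\le8$, then no path with inner vertex set $X$ joins two distinct vertices of $N(X)$.
- **(S6)** Deleting a cycle of length at most 9 never leaves two nonadjacent sets of at least $K$ vertices each that partition the remaining vertices.

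**Lemma 3.** *For $\alpha\ge6/5$, an $\alpha$-approximation for structured graphs yields an $(\alpha+9\varepsilon)$-approximation for all graphs.*

The proof is in Appendix A. From now on, $G$ is structured.

### 2.2 Canonical 2-Matching

Fix a connected set $R_0$ of $K$ vertices. Given a path $q_0q_1\dots$ and an edge $q_0q_i$ with $i\ge2$, a *rotation* replaces $q_{i-1}q_i$ by $q_0q_i$. This makes $q_{i-1}$ an end.

**Definition 2 (canonical).** A $C_{\le4}$-free 2-matching $M$ of $G-R_0$ is *canonical* if each of its $\ell$-paths $P$ satisfies the following.

- **(M1)** Before or after one rotation, no end of $P$ is adjacent to a vertex at distance at least 4 from it along the path.
- **(M2)** Each end of $P$ has a neighbor outside $P$. If an end is adjacent to another path of $M$, before or after one rotation, then that path has at least $2\ell+1$ vertices.
- **(M3)** If $\ell=3$, the two ends are not adjacent to two distinct vertices of a single other path or 5-cycle of $M$.
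- **(M4)** If $\ell\ge6$, the first six vertices from either end and a 5-cycle of $M$ do not induce a Hamiltonian graph.

**Lemma 4.** *In polynomial time we can find a canonical $M$ whose number $p$ of paths satisfies $n-K+p\le(1+\varepsilon)\,\mathrm{opt}$.*

The proof is in Appendix B. We fix this $M$.

### 2.3 Credit Scheme and Passes

Let $R\supseteq R_0$, and call the vertex of $G/R$ that represents $R$ the *root*. The algorithm uses only $R=R_0$, but the analysis needs larger sets. We always count vertices in $G$.

A *cluster* is a connected subgraph of $G/R$ made of one or more blocks, together with stems and tails.

- A *block* is a maximal 2EC subgraph that contains an edge or the root.
- A *stem* is a path of bridges between two blocks.
- A *tail* is a path of bridges from a block to a leaf.

Vertices outside blocks have degree at most 2 in the cluster. The *length* of a stem or tail is the number of such vertices on it.

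**Definition 3 (partial solution).** A spanning subgraph $H$ of $G/R$ is a *partial solution* if the following hold.

- **(H1)** Every component is a cycle of $M$, a path of $M$, or a cluster, and the root lies in a block.
- **(H2)** Every component of $M$ lies within one component of $H$, and every tail is an end segment of a path of $M$.
- **(H3)** Every cluster has at least 8 vertices, and at least 15 if it has a tail of length at least 6.

We assign credits as follows.

| Object | Credit |
|---|---|
| cycle $C$ of $M$ | $\lvert C\rvert/5$ |
| $\ell$-path of $M$ | $(\ell+11)/5$ |
| cluster | $1$ |
| block | $1$ |
| stem of length $k$ | $k/5$ |
| tail of length $\tau$ | $t(\tau)=\max\{1,(\tau+3)/5\}$ |

The *cost* of $H$, or of a union of its components, is the number of edges plus the credits. A cycle thus costs $\frac65|C|$, and an $\ell$-path costs $\frac65(\ell+1)$.

We *make progress* if we find a partial solution of no larger cost that has fewer vertices once all blocks are contracted. All our steps visibly preserve (H1) and (H2). They preserve (H3) whenever an existing cluster takes part, because a new tail of length at least 6 comes from an old such tail or from a path with at least 7 vertices. We check (H3) separately in the other cases.

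A *pass* from $w$ to $w'$, where possibly $w=w'$, changes some components of $H$ into one connected graph of the following shape. It has a connected *core* that contains $w$ and $w'$ and whose bridges all separate $w$ from $w'$. The other vertices hang off the core in stems, blocks, and tails. The pass has *gain* $g$ if the cost drops by at least $1+g$ when the core and the new component get no credit.

**Lemma 5.** *Let $w,w'$ lie in one component of $H$.*

- *(a) In a cycle $C$, there is a pass of gain $(|C|-5)/5$. The gain is 1 larger if $w$ and $w'$ are the ends of a Hamiltonian path of $G[C]$.*
- *(b) In an $\ell$-path, let the core be the subpath from $w$ to $w'$. Suppose it has $s$ vertices and leaves $\sigma$ tails of length 1. The gain is $(s-\sigma)/5$ with two tails, $(s+3-\sigma)/5$ with one tail, and $(\ell+6)/5$ with none.*
- *(c) In a cluster, let the core be a $w$–$w'$ path together with the blocks it meets. The gain is at least 1 if the core contains a block. Otherwise it is at least $(s-1)/5$, where $s$ is the number of vertices in the core.*

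*Proof.* For (a), keep the cycle or the Hamiltonian path. For (b), the gain is $(\ell+6)/5$ minus the credits of the tails, and $t(\tau)=(\tau+3)/5$ except that $t(1)$ is larger by $1/5$.

For (c), the credit of the cluster is always released. If the core contains a block, its credit is released too, and stems and tails only get shorter. Otherwise the core lies on one stem, giving gain $s/5$, or on one tail of length $k+s+\tau'$. That tail becomes a stem of length $k$ and at most one tail of length $\tau'$, which together need at most $k/5+(\tau'+4)/5$. ∎

**Observation 6.** *Suppose that $k$ disjoint passes are joined into a cycle by $k$ edges. The cores and these edges form one block, and the cost changes by at most $2-\sum_i g_i$, where the $g_i$ are the gains. Subject to (H3), a total gain of at least 2 makes progress.*

Indeed, we pay for $k$ edges, one block, and one cluster.

### 2.4 Rings, Bridge Covering, and Gluing (Proof of Theorem 1)

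By Lemma 5, only one pass has negative gain. In a 3-path $uav$, the pass from $a$ to $a$ gains $-1/5$. The pass from $u$ to $v$ gains $9/5$, and all other passes gain $4/5$.

We therefore group the components of $H$ into *units*. Initially the 3-paths are *loose*, and every other component is a unit. Suppose that a loose path $uav$ and distinct units $U_1,\dots,U_k$, with $k\ge0$, are joined by edges into a cycle $u,a,v,U_1,\dots,U_k,u$. We may then replace them by their union, a new unit called a *ring*. Its *members* are $\{u\},\{v\},U_1,\dots,U_k$. The ring is *simple* if every $U_i$ is a 5-cycle. Forming rings does not change $H$.

The following lemmas are proved in Sections 3, 4, and 5. Each holds in polynomial time.

**Lemma 7.** *We can make progress or partition the vertices into units so that all rings are simple.*

**Lemma 8.** *Given such a partition, we can make progress if some cluster has a bridge or some path of $H$ has at least 9 vertices.*

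**Lemma 9.** *Given such a partition, suppose that Lemma 8 does not apply and that $H$ is not a single block. Suppose also that $\mathrm{opt}(W)\le\mathrm{cost}(W)$ for every union $W$ of components that omits the root and at least one further component. Then we can make progress.*

**Proposition 10.** *From any partial solution $H$, we can compute in polynomial time a 2EC spanning subgraph of $G/R$ with at most $\mathrm{cost}(H)-2$ edges.*

*Proof.* We use induction on $|V\setminus R|$. For $W$ as in Lemma 9, the components in $W$ and an isolated root form a partial solution for the larger root set $V\setminus W$. Its cost is $\mathrm{cost}(W)+2$, so $\mathrm{opt}(W)\le\mathrm{cost}(W)$ by induction. This inequality is needed only in the analysis, and no recursive call is made.

Lemmas 7–9 now give progress until $H$ is a single block, which takes at most $n$ steps. That block and its cluster hold 2 credits. ∎

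*Proof of Theorem 1.* Start with $M$ and the isolated root $R_0$. This partial solution costs $\frac65(n-K+p)+2$. By Lemma 4 and Proposition 10, we obtain a solution for $G/R_0$ with at most $\frac65(1+\varepsilon)\,\mathrm{opt}$ edges.

Add a spanning tree of $G[R_0]$. Only its edges can be bridges, and one more edge covers each of them. This adds at most $2K\le2\varepsilon n$ edges, so the ratio on structured graphs is at most $6/5+4\varepsilon$. Apply Lemma 3 and rescale $\varepsilon$. ∎

### 2.5 Conclusion

The constant $6/5$ is optimal for our lower bound, even on structured graphs. Join a clique on $K+20$ vertices completely to $h$ disjoint 5-cycles. For large $h$ this graph is structured, and it has a $C_{\le4}$-free 2-factor with $5h+K+20$ edges. Yet every solution has at least six edges incident to each 5-cycle.

This example is not a hardness result, and whether 2ECSS admits a ratio below $6/5$ remains open. Forbidding 5-cycles as well makes the 2-matching problem NP-hard [CP80].

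## 3 Rings

### 3.1 Passes through Units

**Lemma 11.** *For all vertices $w,w'$ of a unit $U$, there is a pass within $U$ with the following properties.*

- *(a) Its gain is at least 0.*
- *(b) Its gain is at least $1/5$ if $U$ is not a 5-cycle, $w\ne w'$, and $w,w'$ are not the inner vertices of a 4-path of $H$.*
- *(c) If $U$ is a simple ring, its gain is at least $4/5$, and at least $9/5$ if $w,w'$ lie in different members.*

*Proof.* For components, this is Lemma 5. For a ring with 3-path $uav$, we use induction.

If $w,w'$ lie in different members, follow the side of the ring that contains $uav$, gaining $9/5$. If $w=a\ne w'$, leave $a$ through $u$ or $v$ and follow the ring, gaining $4/5$.

If $w=w'$ lies on $uav$, or both lie in a member that is a cycle, use the whole ring as the core. We add $k+1$ edges and make $k+1$ passes of total gain at least $9/5$. The cost drops by at least $9/5$, so the gain is $4/5$.

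In the remaining case, $w,w'$ lie in one member $U_i$ that is not a cycle, and we pass within $U_i$. ∎

### 3.2 Proof of Lemma 7

By (M2), each end of a 3-path has an outside neighbor, and all such neighbors lie in components of $H$ with at least 5 vertices. In particular, they lie in units.

**Step 1: absorbing the loose paths.** Let $G^\circ$ be the multigraph whose nodes are the units and the ends of the loose paths. It has all edges of $G$ between distinct nodes. For each loose path $Q=uav$, it also has an edge $e_Q=uv$ that stands for $Q$. The middle vertices are omitted.

Suppose some $e_Q$ lies on a cycle of $G^\circ$, and take a shortest cycle that contains any such edge. If it contains both ends of another loose path $Q'$, then it contains $e_{Q'}$ by minimality. So it makes at most one pass through each loose path. If it meets a second loose path, its gain is at least $9/5+4/5$ and we make progress. Otherwise it defines a ring, which we form, and we repeat.

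Now suppose that loose paths remain and every $e_Q$ is a bridge of $G^\circ$. Deleting these edges splits $G^\circ$ into *regions*, and the edges $e_Q$ join the regions into a forest. Let $L$ be a leaf of this forest, incident to $e_Q$. All neighbors of $L$ in $G$ are middle vertices of loose paths. Both $L$ and $\overline L$ contain an end of $Q$ and a neighbor of that end. By (S2), $L$ is adjacent to at least three middle vertices.

Start at any leaf $L_1$, and write $Q_i$ for the loose path at the leaf $L_i$. From $L_i$, move to an adjacent middle vertex $a_{i+1}$ that lies on neither $Q_i$ nor $Q_{i-1}$. If its path belongs to a tree not yet visited, continue within that tree to any leaf $L_{i+1}$. Otherwise it belongs to the tree of some $L_j$ with $j\le i$, and we close a cycle by continuing to $L_j$.

This cycle traverses $i-j+1$ distinct trees. Each traversal begins with a pass from a middle vertex to an end, of gain $4/5$, and no pass has negative gain. If $i-j\ge2$, the total gain is at least $12/5$. Otherwise $a_{i+1}\notin Q_j$, so the last traversal also crosses $Q_j$ from end to end, and the total is at least $13/5$. Either way we make progress.

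**Step 2: rings that are not simple.** We may now assume that no loose path remains. Suppose a unit $U$ is a ring with 3-path $uav$ and a member $U_i$ that is not a 5-cycle. Let the ring enter and leave $U_i$ at $w$ and $w'$.

The ring itself has total gain at least $9/5+1/5$, so we make progress, in each of these cases:

- $U_i$ is a cycle;
- $U_i$ has at most two vertices;
- Lemma 11(b) applies to $w,w'$.

In the remaining case, let $Y$ be the set of inner vertices of a 4-path of $H$ if $w$ is such a vertex, and let $Y=\{w\}$ otherwise. Then $w'\in Y$ and $|U_i\setminus Y|\ge2$.

Suppose that $G/R-Y-a$ has a path from $U_i\setminus Y$ to another member of $U$. Choose it so that its interior avoids $U$ and visits each unit at most once. Continue it around the ring, through $uav$, back to $w$ or $w'$. Lemma 11(b) applies to the resulting pass through $U_i$, so this cycle has gain at least 2.

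Otherwise $Y\cup\{a\}$ separates $U_i\setminus Y$ from the other members. If $|Y|=1$, this contradicts (S2). So let $Y$ be the interior of a 4-path $P$.

By (M2), neither $u$ nor $v$ is adjacent to $P$, so $1<i<k$. Hence the side of the cut that contains $u$ and $v$ contains $U_1$ and $U_k$, and it has at least 12 vertices. The other side contains the ends of $P$ and the components of $H$ adjacent to them. By (M2) and (H3), these components are cycles or have at least 8 vertices. So (S3) forces both ends of $P$ to be adjacent to the same cycle of $H$. Passing through that cycle and through $P$ from end to end gains at least 2.

**Step 3: property (H3).** The last move creates a cluster with at least 9 vertices and no tail. Every other cycle used above contains a 3-path and a component with at least 5 vertices, so its cluster has at least 8 vertices.

Suppose no old cluster takes part and a tail of length at least 6 arises from a path $P$. Then $P$ has at least 7 vertices. Consider the edges by which the cycle leaves ends of 3-paths. They cannot all enter $P$. In Step 1 there are at least three of them, and $P$ is passed only once. In Step 2 there are two, and by (M3) they would enter the same vertex of $P$. The cycle would then consist of $uav$ and a single-vertex pass through $P$, and we never use such a cycle. So the cluster has at least $3+7+5=15$ vertices. ∎

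## 4 Bridge Covering

Let $D$ be a unit. A *link* of $D$ is either an edge outside $H$ with both ends in $D$, or a path between vertices of $D$ through one component of $G/R-D$. Such a component is a union of units. If the link visits $j$ units, we add its $j+1$ connecting edges and pass through these units. By Lemma 11(a), the cost rises by at most 1. A link can therefore be used like a single edge of a new block or core, and links through different components can be used together.

Let $D$ be a path or cluster of $H$, partitioned into consecutive parts $Q_0,\{q_1\},\dots,\{q_d\},F$. Assume that consecutive parts are joined by one bridge of $H$ and that $|F|\ge2$. A *closure* is one of the following operations:

- add a link from $Q_0$ to $F$;
- for some $2\le i\le d$, add a link from $Q_0$ to $q_i$ and a link from $q_{i-1}$ to $F$, not through the same component, and delete $q_{i-1}q_i$.

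A closure costs at most 1. It creates a cycle through $Q_0$, all of $q_1,\dots,q_d$, and $F$. If $d=0$, a closure exists because $G$ is 2EC.

Let $S_0$ be the union of $Q_0$ and the components of $G/R-D$ adjacent to it.

**Lemma 12.** *Suppose that $d\ge1$, $|S_0|\ge2$, and there is no closure. Then $d\ge5$. Moreover, there is a set $S$ consisting of $S_0$, two of the $q_i$, and components of $G/R-D$, such that $N(S)$ is contained in the other $d-2$ vertices $q_i$.*

*Proof.* We have $N(S_0)\subseteq\{q_1,\dots,q_d\}$. By (S2), $Q_0$ has links to some $q_i$ and $q_j$ with $2\le i<j\le d$.

Neither $q_{i-1}$ nor $q_{j-1}$ has a link to $F$. If such a link used a component adjacent to $Q_0$, we would get a closure of the first kind, and otherwise one of the second kind.

Let $S$ consist of $S_0$, the vertices $q_{i-1},q_{j-1}$, and all components of $G/R-D$ adjacent to these two vertices. Then $N(S)$ is as claimed and $F\subseteq\overline S$. By (S2), $d-2\ge3$. ∎

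**Corollary 13.** *Let $Q_0=\{q_0\}$, where $q_0,\dots,q_5$ is an end segment of a path of $M$, and let $d=5$. If there is no closure, then the set $S$ exists and $|\overline S|\le8$.*

*Proof.* By (M2), $q_0$ has a neighbor outside its path of $M$. This neighbor is not in $F$, so it lies in another component of $H$, with at least 5 vertices. Hence Lemma 12 applies, $|S|\ge8$, and $|N(S)|=3$.

If $|S|=8$, that component has exactly 5 vertices, so it is a 5-cycle by (M2) and (H3). Then (S4) contradicts (M4). Thus $|S|\ge9$, and (S3) gives the claim. ∎

*Proof of Lemma 8.* We distinguish four cases.

**Case 1: a stem of length $k$.** Let $Q_0$ be the part of the cluster on one side of the stem, and let $d=\min\{k,4\}$. By Lemma 12 there is a closure. It either merges the blocks at the two ends of the stem, or absorbs at least five stem vertices into a block. Both release one credit.

**Case 2: a tail of length $\tau\ge7$.** Let $Q_0$ be the cluster without the tail, and let $d=4$. By Lemma 12 there is a closure. It absorbs at least five tail vertices, which releases at least $t(\tau)-t(\tau-5)=1$.

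**Case 3: a tail of length $\tau\le6$.** Let $Q_0$ be the leaf, let $d=\tau-1$, and let $F$ be the rest of the cluster. If $\tau=1$, a closure exists. If $2\le\tau\le5$, then by (M2) the leaf is adjacent to $F$ or $|S_0|\ge2$, so Lemma 12 gives a closure. If $\tau=6$, then $|F|\ge9$ by (H3), so Corollary 13 gives one. The closure absorbs the whole tail into an existing block and releases at least one credit.

**Case 4: an $\ell$-path with $\ell\ge9$.** Let $Q_0$ be an end and let $d=5$. Suppose that neither end admits a closure. By Corollary 13, $R\subseteq S$ for both ends. So the root's component $X$ of $G/R-D$ is adjacent only to vertices that are among both the first six and the last six of the path. Hence $|N(X)|\le3$, and neither end is adjacent to $X$. Then $\overline X$ contains at least six path vertices and a component with at least 5 vertices adjacent to an end. This contradicts (S3).

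A closure therefore exists. It creates a block with at least seven vertices of the path and leaves at most one tail of the path, of length at most $\ell-7$. The cost changes by at most
$$1+2+\max\{1,(\ell-4)/5\}-(\ell+11)/5=0.$$

The new cluster has at least 9 vertices. If another path contributes a tail of length at least 6, it has at least 16. If the path's own tail has length at least 6, then $\ell\ge13$. In that case some link of the closure leaves the path, by (M1). The first such link enters a component with at least 5 vertices, by (M2). So (H3) holds. ∎

## 5 Gluing

We prove Lemma 9. Every unit is now a bridgeless cluster, a cycle, a simple ring, or an $\ell$-path with $\ell\le8$ and $\ell\neq3$.

Contract the units, and let $r$ be the unit of the root. Let $\Gamma$ be a *segment* containing $r$, that is, a maximal 2-connected subgraph of the contracted graph. It may consist of two nodes joined by parallel edges.

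Passes through $r$ gain 1. So a cycle of $\Gamma$ through $r$ makes progress if its other passes gain at least 1 in total. We assume that none of the cycles considered below does so, and derive a contradiction. Each of them can be found in polynomial time.

### 5.1 Colors and Classes

Let $D\ne r$ be a unit of $\Gamma$. Its *attachments* are its vertices incident to edges of $\Gamma$. Its *pendant parts* are the components of $G/R-D$ that do not contain the root. From now on, passes and links of $D$ use only $D$ and its pendant parts.

Let $e$ be an edge of $\Gamma$ from $D$ to $D'$. If $D'=r$, the *color* of $e$ at $D$ is $e$ itself. Otherwise consider the units other than $r$ that lie on every $D'$–$r$ path in $\Gamma-D$, including $D'$. The color of $e$ is the one closest to $r$.

By Menger's theorem, two edges at $D$ lie on a common cycle through $r$ exactly if their colors differ. Such a cycle visits those of the two colors that are units. In particular, $D$ has at least two colors.

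Two distinct attachments form a *good pair* if one of the passes described in this paper joins them with gain at least 1. The *classes* of $D$ are the components of the graph of good pairs. A class is *trivial* if it is a single vertex. Our assumption has two consequences.

- **(G1)** It is not the case that all passes through $D$ can be made with gain at least 1.
- **(G2)** All edges of $\Gamma$ at a nontrivial class have the same color, and this color is a unit. In particular, the attachments of $D$ do not form a single nontrivial class.

**Lemma 14.** *Every unit $D\ne r$ of $\Gamma$ has at least 4 vertices, at least 3 attachments, and at most 3 classes. If it has 3 classes, then it has at least 8 vertices, some class is nontrivial, and any two of its vertices are joined by a pass of gain at least $3/5$.*

*Proof.* Let $A$ be the set of attachments, and let $I$ be the union of $D\setminus A$ and the pendant parts. Then $N(I)\subseteq A$ and $R\subseteq\overline I$. By (S2) and (S3), we have $|A|\ge3$ if $|I|\ge2$, and $|A|\ge4$ if $|I|\ge9$.

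By (G1), $D$ is not a cluster, a 1-path, or a cycle of length at least 10. A 2-path or a ring with $k=0$ has at least two attachments, and any two of its vertices form a good pair. So (G2) excludes these. Hence $D$ has at least 4 vertices and $|A|\ge3$.

**Case 1: $D$ is a simple ring with 3-path $uav$.** It has at least 8 vertices, and all passes gain at least $4/5$. Attachments in different members form a good pair. So the attachments other than $a$ either form one class or lie in one member. A 5-cycle contains at most two classes, since consecutive attachments form a good pair. Thus $D$ has at most three classes.

Suppose there are three trivial classes. They are $a$ and two vertices of one 5-cycle, and $|I|\le8$. Then $k=1$, and neither $u$ nor $v$ is adjacent to a pendant part, as that part would have at least 5 vertices. So $u$ and $v$ each have a neighbor on the 5-cycle. By (S2), they have at least two neighbors there in total. This contradicts (M3).

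**Case 2: $D=q_1\dots q_\ell$ with $4\le\ell\le8$.** By Lemma 5(b), an end that is an attachment forms a good pair with every other attachment, contrary to (G2). So each end is adjacent to a pendant part with at least 5 vertices.

A link between the two ends would give every pass the gain $(\ell+1)/5\ge1$, contrary to (G1). So no pendant part is adjacent to both ends. Hence $|I|\ge12$ and $|A|\ge4$.

Apply (S2) to $q_1$ together with its adjacent pendant parts. It follows that $q_1$ has links to at least two of $q_3,\dots,q_{\ell-1}$. Let $q_b$ be the last of them, so $b\ge4$. Symmetrically, let $q_c$ be the first vertex to which $q_\ell$ has a link, so $c\le\ell-3$.

If $b\ge c$, the two links make $D$ 2EC. Then every pass gains $(\ell-4)/5$. Consecutive attachments form a good pair, because the edge between them can be deleted. Since $A$ occupies at least four of the $\ell-2$ inner positions, there are at most $\ell-5$ classes. Three classes force $\ell=8$, and the claims follow.

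If $b<c$, then $\ell=8$, $b=4$, and $c=5$, so $q_1$ has links to $q_3$ and $q_4$. The cores $q_2q_1q_3$, $q_2q_1q_3q_4$, and $q_3q_2q_1q_4$ each use one link in place of one path edge. Each leaves one tail of length at most 5 and so gains at least $6/5$. Thus the attachments among $q_2,q_3,q_4$ lie in one class. By symmetry, $D$ has at most two classes.

**Case 3: $D$ is a cycle $C$ with $5\le|C|\le9$.** Call the maximal arcs of attachments *runs*, and the arcs between them *gaps*. Each run lies in one class, so there are at most $\lfloor|C|/2\rfloor$ classes. If $|C|\ge8$, every pass gains at least $3/5$. It remains to exclude Cases 3.1 and 3.2 below.

Both use the following fact. If a link joins the successors of two nonconsecutive attachments $x,y$, then $x,y$ is a good pair. Indeed, go backward from $x$ to the successor of $y$, take the link, and go forward to $y$. The same holds for predecessors.

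**Case 3.1: $|C|\ge6$ and there are $\lfloor|C|/2\rfloor$ classes.** Then the runs are the classes. All runs and gaps are single vertices, except that one of them may have two. By the fact above, no link joins two gaps.

For a gap $g$, let $W_g$ be the union of the pendant parts adjacent to it. The sets $g\cup W_g$ are pairwise disjoint and have all their neighbors in $A$. By (S6), the pendant parts have fewer than $K$ vertices in total, so optimal covers can be found by enumeration.

Suppose $\mathrm{opt}(g\cup W_g)\le\mathrm{opt}(W_g)+|g|$ for some gap $g$. Take as a core the path $C-g$ together with an optimal cover of $g\cup W_g$. By the hypothesis of Lemma 9, it has at most $|C|-1+\mathrm{cost}(W_g)$ edges. So the two attachments next to $g$ form a good pair, although they lie in different classes.

Hence $\mathrm{opt}(g\cup W_g)\ge\mathrm{opt}(W_g)+|g|+1$ for all gaps. Let $m=\sum_g\mathrm{opt}(g\cup W_g)\ge6$. The cycle $C$ and optimal covers of the sets $W_g$ form a 2EC subgraph. Its number of edges is
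$$|C|+\sum_g\mathrm{opt}(W_g)\le1+\sum_g\big(|g|+1+\mathrm{opt}(W_g)\big)\le m+1\le\tfrac65m.$$
Every solution has at least $m$ edges inside its vertex set, which contradicts (S1).

**Case 3.2: $|C|\in\{8,9\}$ and there are three trivial classes.** Here $|I|\le8$, so the pendant parts have at most three vertices in total.

Suppose a pendant part exists, and take an $\ell$-path of $H$ in it. By (M2), its ends have no outside neighbors except on $C$. We can therefore attach it to $C$ with two edges, which lowers the cost by $(\ell+1)/5\ge2/5$. Then every pass gains at least 1, contrary to (G1). Hence $I=C\setminus A$.

If $\mathrm{opt}(I)\ge|I|+2$, then $C$ is contractible. So $G[I]$ has a Hamiltonian path $P$ whose ends both have neighbors in $A$. By (S5), both ends are adjacent to the same attachment $a_1$ and to no other.

The successors of the attachments form an independent set, and so do their predecessors. A gap of size 1 is adjacent to two attachments, so it is an inner vertex of $P$. Its two neighbors on $P$ are then neither successors nor predecessors of attachments. This is possible only for gap sizes $1,1,4$. There the two single gaps would have the same two neighbors on $P$, which is impossible.

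So the gap sizes are $2,2,2$. Write $C=a_1x_1y_1a_2x_2y_2a_3x_3y_3$. The path $P$ alternates between the $x_i$ and the $y_i$, and its ends are $x_1$ and $y_3$. It contains $y_1x_2$ or $y_2x_3$, since otherwise both $y_1$ and $y_2$ would be neighbors of $x_1$ on $P$. By symmetry, assume it contains $y_1x_2$.

- If $y_2x_3\in E$, then $a_2x_2y_1x_1a_1y_3x_3y_2a_3$ is a Hamiltonian path of $G[C]$.
- Otherwise $P$ contains $y_2x_1$, and $a_2y_1x_2y_2x_1a_1y_3x_3a_3$ is one.

Either way $a_2,a_3$ is a good pair, a contradiction. ∎

### 5.2 Proof of Lemma 9

Call a unit $D\ne r$ of $\Gamma$ *exposed* if no set of at most two units other than $D$ and $r$ separates it from $r$ in $\Gamma$. Every neighbor of $r$ is exposed.

Let $D$ be exposed, and let the unit $F$ be one of its colors. Let $Z$ be the union of the components of $\Gamma-D-F$ that do not contain $r$. An edge of $\Gamma$ at $F$ is *inner* if it leads to $Z\cup\{D\}$, and *outer* otherwise. An attachment of $F$ is inner or outer if it is incident to such an edge. It may be both.

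**Lemma 15.**

- *(a) The inner edges are exactly the edges of color $D$ at $F$.*
- *(b) $F$ is exposed.*
- *(c) If $F$ has at least two outer attachments, then they do not all lie in one class.*
- *(d) If $F$ has at most two classes, then it has only one inner attachment or only one outer attachment.*

*Proof.* Each component of $Z$ is adjacent to both $D$ and $F$. By the definition of colors, no single unit separates $F$ from $r$ in $\Gamma-D$.

(a) In $\Gamma-F$, the other end of an inner edge reaches $r$ only through $D$. No further unit separates $D$ from $r$ there, because $D$ is exposed. The other end of an outer edge reaches $r$ without $D$.

(b) Delete at most two units other than $F$ and $r$. If one of them is in $Z\cup\{D\}$, then $F$ still reaches $r$ in $\Gamma-D$. Otherwise $F$ still reaches $D$, and $D$ still reaches $r$.

(c) Otherwise, by (G2), all outer edges have the same color. This color is a unit that separates $F$ from $r$ in $\Gamma-D$.

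(d) Suppose there are at least two attachments of each kind. By (c), $F$ has two classes, and both contain outer attachments. By (a) and (G2), a class with both an inner and an outer attachment is trivial. So both classes are trivial, and $F$ has only two attachments. This contradicts Lemma 14. ∎

**Lemma 16.** *Let $D$ be exposed. For the color $F$ of each nontrivial class of $D$, suppose that $w_F$ is the only inner or the only outer attachment of $F$. Let $T$ consist of these vertices and the trivial classes of $D$. Then $T$ separates $D\setminus T$ from $R$ in $G$. If $w_F$ is the only outer attachment, then $T$ also separates $F\setminus\{w_F\}$ from $R$.*

*Proof.* Consider a path from $D$ to $R$ that avoids $T$. It leaves $D$ for the last time at a nontrivial class, of color $F$ say. It must then use both an inner and an outer edge of $F$, so it meets $w_F$. For the last claim, a path from $F$ to $R$ uses an outer edge of $F$ or visits $D$. ∎

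Note that $|T|$ is at most the number of classes of $D$. We obtain the following statement.

> $(\ast)$ An exposed unit $D$ with at most two classes has a nontrivial class whose color has three classes.

Indeed, $D$ has a nontrivial class, because it has at least three attachments. If $(\ast)$ failed, Lemmas 15(d) and 16 would give at most two vertices that separate $D\setminus T$ from $R$. As $|D\setminus T|\ge2$, this contradicts (S2).

Apply $(\ast)$, if necessary, to a neighbor of $r$. By Lemma 15(b), there is an exposed unit $D$ with three classes. By Lemma 14, no cycle through $r$ contains $D$ and a second unit with three classes, since the two would gain $6/5$ together.

Let $F$ be the color of a nontrivial class of $D$. An inner and an outer edge of $F$ lie on a cycle through $r$, and this cycle visits $D$. So $F$ has at most two classes.

By $(\ast)$, $F$ has a nontrivial class whose color $F'$ has three classes. If $F'\neq D$, then an edge at this class and an inner edge lie on a cycle through $r$, $D$, and $F'$, which is excluded. So $F'=D$, and this class contains no outer attachment. All outer attachments therefore lie in the other class of $F$. By Lemma 15(c), there is only one of them.

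This holds for every nontrivial class of $D$, and by Lemma 14 there is at least one. Lemma 16 now gives a set $T$ of at most three vertices that separates $D\setminus T$ and $F\setminus\{w_F\}$ from $R$. These two sets have at least $(8-2)+(4-1)=9$ vertices together. This contradicts (S3) and proves Lemma 9. ∎

## Appendix A. Reduction to Structured Graphs

We prove Lemma 3 with a recursive algorithm that allows multigraphs. Instances with $n\le K^2$ are solved by enumeration. We split at cut vertices, delete loops, and delete parallel copies of edges in 2-vertex-connected graphs. These standard steps preserve the optimum [GGJ23].

We then remove violations of (S1)–(S6), in this order. If there is none, we call the given algorithm. We use two kinds of steps.

- A *$(\Delta,\Delta')$-replacement* produces a 2EC graph $G'$ with fewer vertices and $\mathrm{opt}(G')\le\mathrm{opt}(G)-\Delta'$. Every solution for $G'$ must lift to one for $G$ with at most $\Delta$ more edges, and we require $\Delta\le\frac65\Delta'$.
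- A *split* applies when $V=X\cup T\cup Y$, there is no edge between $X$ and $Y$, and $|X|,|Y|\ge K$. We solve $G/(V\setminus X)$ and $G/(V\setminus Y)$, whose optima sum to at most $\mathrm{opt}(G)$. We then complete the union with at most 9 edges.

By induction, the output has at most $\alpha\,\mathrm{opt}+9\max\{0,n/K-1\}\le(\alpha+9\varepsilon)\,\mathrm{opt}$ edges. Violations can be found by enumerating sets of constant size, and the recursion has polynomial size.

Contracting a contractible subgraph is a replacement, which handles (S1). For (S6), we split and add the cycle. It remains to treat small cuts.

### A.1 Sides of a Cut

Let $T=N(X)$ with $|T|\in\{2,3\}$, and let $Y=\overline X$. We may assume $N(Y)=T$, by 2-vertex-connectivity or, for $|T|=3$, by (S2). *Side 1* is the graph on $X\cup T$ formed by the edges incident to $X$, and *side 2* is $G-X$. Both are connected, because every component of $G-T$ has at least two neighbors in $T$.

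A *solution* of a side is a spanning subgraph of it that is 2EC after identifying $T$. Its *vector* has an entry for each $z\in T$. This entry is the size of a minimum edge cut separating $z$ from $T\setminus\{z\}$, capped at 2.

Solutions of the two sides combine to a solution for $G$ exactly if their vectors sum to at least 2 in every entry. In particular, two connected solutions combine. A solution with $j$ components becomes connected after adding $j-1$ edges of its side.

If $|X|,|Y|\ge K$, we split and make both sides connected with at most 4 edges. Otherwise let $X$ be the smaller side, so that its solutions can be enumerated. Let $m=\mathrm{opt}(X)\ge|X|+1$ be the minimum size of a solution of side 1. Let $m'\le m+|T|-1$ be the minimum size of a connected one.

### A.2 Two-Vertex Cuts

Let $T=\{a,b\}$ and $|X|\ge2$. By (S1), every 2EC solution of side 1 has more than $\frac65m$ edges.

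**Case $m'=m$.** Replace $X$ by one vertex adjacent to $a$ and $b$. The new path lifts to a connected solution with $m$ edges. Conversely, the path can replace any solution of side 1 that is not 2EC. It can replace a 2EC one, which has at least $m+1$ edges, after adding at most one edge to side 2. This is an $(m-2,m-2)$-replacement.

**Case $m'=m+1$.** We claim that every 2EC solution of side 1 has at least $m+2$ edges. For $m\ge5$ this follows from (S1). For $m\le4$ we have $|X|\le3$. As $G$ is simple, a minimum solution is then a cycle on $X\cup\{a\}$, say. A 2EC solution would give $b$ two neighbors in $X$, and one of them is next to $a$ on this cycle. That yields a connected solution with $m$ edges, a contradiction.

Replace $X$ by an edge $ab$. This is an $(m,m)$-replacement: solutions with vector entries $0,1,2$ have at least $m,m+1,m+2$ edges. They correspond to nothing, the new edge, and the new edge plus at most one edge of side 2, respectively.

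### A.3 Three-Vertex Cuts

Let $T=\{a,b,c\}$. Up to permutation, the possible vectors are
$$000,\quad110,\quad220,\quad111,\quad211,\quad221,\quad222.$$
Consider the following kinds of solutions of side 1:

- (i) a connected one with $m$ edges;
- (ii) one with vector $221$ or $222$ and at most $m+1$ edges;
- (iii) one with vector $222$ and at most $m+2$ edges.

**Lemma 17.** *A replacement exists in each of the following cases.*

- *(a) $m\ge10$, and one of (i)–(iii) exists.*
- *(b) $m\ge6$, $m'=m+1$, and (ii) does not exist.*
- *(c) $m\ge6$, $m'=m+2$, and (iii) does not exist.*

*Proof.* (a) Contract $X\cup T$. To lift a solution, use (i), (ii), or (iii), and add at most 2, 1, or 0 edges to side 2, respectively. This is an $(m+2,m)$-replacement.

(b) Replace $X$ by two copies of each of $ab$, $bc$, and $ca$. The seven vectors above are matched or exceeded using $0,1,2,2,2,3,3$ new edges, respectively.

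A solution of side 1 with $m$ edges has vector $000$ or $110$, because $220$ would give (ii) after adding an edge. A solution with $m+1$ edges needs at most two new edges. So the optimum drops by at least $m-1$.

Conversely, suppose a solution for $G'$ uses $j$ new edges. If $j=0$, add a minimum solution of side 1. If $j\ge1$, then side 2 has at most $j$ components. Connect them with at most $j-1$ edges, and add a connected solution of side 1 with $m+1$ edges. This is an $(m,m-1)$-replacement.

(c) A minimum solution of side 1 consists of three 2EC components, one for each vertex of $T$. Two edges of side 1 connect them, say as $ab$ and $ac$ would. Replace $X$ by the edges $ab$ and $ac$. A solution for $G'$ then lifts with $m$ more edges.

Conversely, take an optimal solution for $G$, and consider its part on side 1.

- If its vector is $000$, delete it.
- If its vector is $110$ or $220$, it has at least $m+1$ edges, and side 2 has an entry 2. If side 2 is connected, use both new edges. Otherwise side 2 has vector $220$. Add one new edge at the vertex with entry 0, and one edge of side 2 leaving that vertex's component.
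- If it is connected but its vector is not $222$, it has at least $m+2$ edges. Use both new edges and at most one edge to connect side 2.
- If its vector is $222$, it has at least $m+3$ edges. Use both new edges and at most two edges to connect side 2.

Each case saves at least $m-1$ edges, so this is an $(m,m-1)$-replacement. ∎

If $m\ge10$, one of the three cases always applies. This handles (S3).

If $m=|X|+1$, then neither (i) nor (ii) exists. Indeed, a connected solution has at least $|X|+2$ edges, and a solution as in (ii) also contains a cycle. In a violation of (S5), we have $m=|X|+1\ge6$ and $m'=m+1$, so (b) applies. In a violation of (S4), either $m\ge10$ or $m=9=|X|+1$. In the latter case, (iii) would be a Hamiltonian cycle, so (b) or (c) applies. This proves Lemma 3. ∎

## Appendix B. Canonical 2-Matching

We prove Lemma 4. Let $n'=n-K$. Contract $R_0$ in an optimal solution, and take an ear decomposition that starts at the root. It has at most $\mathrm{opt}-n'$ ears, and their interiors cover $G-R_0$ by disjoint paths. So $G-R_0$ has a $C_{\le4}$-free 2-matching with at least $2n'-\mathrm{opt}$ edges. Theorem 2 therefore gives $M$ with
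$$n'+p=2n'-|M|\le\mathrm{opt}+\varepsilon n\le(1+\varepsilon)\,\mathrm{opt}.$$

We then apply changes of at most 30 edges that keep $M$ a $C_{\le4}$-free 2-matching of $G-R_0$, as long as they lexicographically increase the following list:

1. $|M|$;
2. the number of vertices on cycles;
3. the sum of $\ell^2$ over all $\ell$-paths;
4. the number of path ends with a neighbor outside their path.

This takes polynomial time and never increases $p$. We check that the result is canonical.

**(M1), (M4).** A violation lets us close the vertices involved into a cycle of length at least 5, deleting at most one edge to the rest of the path. This does not decrease $|M|$, and it puts more vertices on cycles.

**(M3).** Suppose the ends are adjacent to two distinct vertices of a path. Close a cycle through the 3-path and the subpath between these vertices. If they lie on a 5-cycle instead, use its longer arc. In both cases we add two edges, delete at most two, and put more vertices on cycles.

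**(M2).** Suppose an end of an $\ell$-path, possibly after a rotation, is adjacent to a vertex $z$ of another path. Let that path have $s_1\ge s_2$ vertices on the two sides of $z$. Add the edge to $z$, and cut off the smaller side if it is nonempty. If $s_2=0$, then $|M|$ grows. Otherwise the sum of squares changes by $2(s_1+1)(\ell-s_2)$. Hence $s_2\ge\ell$, and the other path has at least $2\ell+1$ vertices.

Finally, suppose an end $q_0$ of a path $q_0q_1\dots$ has no outside neighbor. It has degree at least 2, so by (M1) it is adjacent to $q_i$ for some $i\in\{2,3\}$. After this rotation, the new end $q_{i-1}$ has no outside neighbor either, by the fourth objective. By (M1), both $q_0$ and $q_{i-1}$ have all their neighbors among $q_0,\dots,q_3$. Thus $|N(\{q_0,q_{i-1}\})|\le2$, contradicting (S2). ∎

## References

- **[Ame26]** A. Jabal Ameli. Improved approximations for two-edge-connected and two-vertex-connected spanning subgraphs. Preprint, 2026, as cited in [NT26].
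- **[BGG+25]** M. Bosch-Calvo, M. Garg, F. Grandoni, F. Hommelsheim, A. Jabal Ameli, A. Lindermayr. A 5/4-approximation for two-edge connectivity. STOC 2025.
- **[BK06]** P. Berman, M. Karpinski. 8/7-approximation algorithm for (1,2)-TSP. SODA 2006.
- **[CL99]** A. Czumaj, A. Lingas. On approximability of the minimum-cost $k$-connected spanning subgraph problem. SODA 1999.
- **[CP80]** G. Cornuéjols, W. Pulleyblank. A matching problem with side conditions. *Discrete Mathematics* 29, 1980.
- **[GGJ23]** M. Garg, F. Grandoni, A. Jabal Ameli. Improved approximation for two-edge-connectivity. SODA 2023.
- **[GHL24]** M. Garg, F. Hommelsheim, A. Lindermayr. Two-edge connectivity via Pac-Man gluing. arXiv:2408.05282.
- **[HLL26]** F. Hommelsheim, A. Lindermayr, Z. Liu. A better-than-5/4-approximation for two-edge connectivity. SODA 2026; arXiv:2509.19655.
- **[HVV19]** C. Hunkenschröder, S. Vempala, A. Vetta. A 4/3-approximation algorithm for the minimum 2-edge connected subgraph problem. *ACM Transactions on Algorithms* 15, 2019.
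- **[KN23]** Y. Kobayashi, T. Noguchi. An approximation algorithm for two-edge-connected subgraph problem via triangle-free two-edge-cover. ISAAC 2023.
- **[KV94]** S. Khuller, U. Vishkin. Biconnectivity approximations and graph carvings. *Journal of the ACM* 41, 1994.
- **[NT26]** T. Noguchi, T. Terao. A simple PTAS for square-free 2-matching. arXiv:2612.02081.
- **[Pós76]** L. Pósa. Hamiltonian circuits in random graphs. *Discrete Mathematics* 14, 1976.
- **[SV14]** A. Sebő, J. Vygen. Shorter tours by nicer ears. *Combinatorica* 34, 2014.
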